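\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{exQ}{The rational field}
\newtheorem*{exI}{An inert prime}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\F}{\mathbf F}
\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}\newcommand{\cE}{\mathscr E}
\newcommand{\fp}{\mathfrak p}\newcommand{\ve}{\varepsilon}
\newcommand{\rbar}{\overline r}\newcommand{\rhobar}{\overline\rho}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\St}{St}

\title{A ghost formula for the slopes of Hilbert modular forms}
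\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F33 (11F41, 11F80, 11F85)}

\begin{document}
\begin{abstract}
The ghost conjecture of Bergdall and Pollack, and the theorems that have followed it, concern the group $\GL_2(\Q_p)$. We find and prove a ghost formula for the slopes of Hilbert modular forms at an unramified prime $p\geq 11$ of arbitrary residue degree, for generic residual representations with a single Serre weight. In each weight we count the eigenforms by an explicit set of indices and attach an explicit integer to each index. We prove that this integer is the slope unless the index satisfies a congruence that we call a resonance. This determines every slope in all weights up to a bound that is exponential in the genericity of the Serre weight, and all but an exponentially small proportion of the slopes in large parallel weight. The proof constructs the local Galois representations by gluing hypergeometric differential equations.
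\end{abstract}
\maketitle

\section{Introduction}

In \cite{BP1,BP2}, Bergdall and Pollack attached an elementary power series $\sum g_i(w)t^i$, the ghost series, to a modular mod $p$ Galois representation that is reducible at $p$. They conjectured that its Newton polygon gives the slopes of the corresponding modular forms in every weight. Liu, Truong, Xiao and Zhao \cite{LTXZ} proved this for $p\geq 11$ and very generic representations. See \cite{Wang} for non-generic cases and \cite{BP3} for sums of residual representations. The proof in \cite{LTXZ} uses interpolation in one weight variable and the $p$-adic Langlands correspondence for $\GL_2(\Q_p)$.

The aim of this article is to show that the phenomenon is not confined to $\GL_2(\Q_p)$. Much less has been known for Hilbert modular forms at a prime of residue degree $f>1$. Birkbeck made computations and conjectures near the boundary of weight space \cite{Bir1} and settled a $2$-adic example \cite{Bir2}. The halo theorem of Ren and Zhao \cite{RZ} is for split primes. On the Galois side, explicit reductions of crystalline representations have mostly been limited to Hodge--Tate weights of size about $p$ or $2p$, or to parameters of large valuation (see \cite{Guz1,Guz2}). We are not aware of even a conjectural formula for the slopes in level prime to $p$.

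Here is the formula. We assume that the residual representation has just one Serre weight, which is the natural analogue of Buzzard's regularity. The eigenforms are then counted by families of integers $(n_j,\ve_j,M_j,N_j)$, where $j$ runs over the $p$-adic embeddings, subject to linear relations and triangle inequalities. The slope is the valuation of
\[
\prod_j p^{n_j}(pM_{j+1})^{\ve_j}\,\frac{(M_j-1)(M_j-2)\cdots(M_j-n_j)}{(N_j+1)(N_j+2)\cdots(N_j+n_j)}.
\]
These products play the role of the ratios $\Delta_i=g_i/g_{i-1}$ of \cite{BP2}. When $f>1$ they are not products of one-variable ghost terms, because each $M_j$ depends on all $f$ weights.

We prove the formula, in every weight, for every index that is not `resonant' (Theorem \ref{thm:main}). Resonances are rare and first occur in very large weight (Corollary \ref{cor:range}). For example, if $p=101$ and the Serre weight is $\bigotimes_j\Sym^{49}$, we determine all slopes in all weights up to $10^{25}$. In large parallel weight the proportion that we miss is then less than $3[F:\Q]\cdot 10^{-24}$, where $F$ is the base field. We do not determine the slopes at resonant indices. There the formula can fail, already over $\Q$.

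Some of our tools are adapted from earlier work. Modules with a Frobenius and a connection in the Kummer tower are due to Breuil and Kisin \cite{Kis}, and the Taylor series for the Galois action is as in \cite{Liu}. Bergdall and Levin \cite{BL} used such modules to compute reductions. Moving across an eigenvariety by Atkin--Lehner twins is an idea of Newton and Thorne \cite{NT}; see also \cite{LWX}. The new ingredient is the construction from hypergeometric equations.

Section \ref{sec:results} defines the ghost indices and states the results, and Section \ref{sec:count} counts the indices. In Sections \ref{sec:hyp} and \ref{sec:galois} we attach to each index a polydisc of trianguline representations with the required reduction and slope. In Section \ref{sec:eigen} we count the eigenforms on each polydisc.

\subsection*{Notations}
Throughout, $p\geq 11$ is unramified in a totally real field $F$, and $\cO_p=\cO_F\otimes\Z_p$. The coefficient field $E/\Q_p$ is finite and is enlarged when needed. It has integers $\cO$ and residue field $\F$, and $v_p(p)=1$. Let $\Sigma=\coprod_{\fp\mid p}\Sigma_\fp$ be the set of embeddings $F\to E$. For $j\in\Sigma$ we write $j+1$ for $j\circ\mathrm{Frob}$.

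Class field theory sends uniformizers to geometric Frobenius elements, and the cyclotomic character $\chi_{\rm cyc}$ has Hodge--Tate weight $1$. For $j\in\Sigma_\fp$, let $\omega_j$ be the fundamental character of $G_{F_\fp}$ with $\omega_j(p)=1$, or its Teichm\"uller lift. Thus $\omega_j^p=\omega_{j+1}$. Finally, $(z)_l=z(z+1)\cdots(z+l-1)$.

\section{Ghost slopes for Hilbert modular forms}\label{sec:results}

\subsection{Spaces of forms}
Let $\mathsf D/F$ be a totally definite quaternion algebra that is split above $p$. Fix a tame level $U^p$ and put $K=\GL_2(\cO_p)$. Fix also a continuous character $\psi:F^\times\backslash\mathbf A_{F,\rm fin}^\times\to\cO^\times$ equal to $\mathrm{Norm}^{-w}$ on $\cO_p^\times$, with $w\in\Z$. If $V$ is a representation of $K$ with central character $\psi^{-1}$, consider the functions $\phi:\mathsf D^\times\backslash\mathsf D_{\rm fin}^\times\to V$ with
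\[
\phi(gzu)=\psi(z)u_p^{-1}\phi(g)\qquad(z\text{ central},\ u\in U^pK).
\]
Let $S(V)$ be the localization of this space at a fixed absolutely irreducible modular representation $\rbar:G_F\to\GL_2(\F)$ of determinant $\overline{\psi\chi_{\rm cyc}^{-1}}$.

A \emph{classical weight} is a $k\in\Z_{\geq2}^\Sigma$ with $k_j\equiv w\bmod 2$ for all $j$. Put $t_j=(w+2-k_j)/2$ and
\[
S_k=S\Big(\bigotimes_j\Sym^{k_j-2}E^2\otimes{\det}^{t_j}\Big).
\]
By the Jacquet--Langlands correspondence this is a space of Hilbert cuspforms of weight $k$ and level prime to $p$. Its Galois representations are normalized to have Hodge--Tate weights $-t_j$ and $-t_j-k_j+1$. We normalize $T_\fp$ integrally, so that the product of the two roots of the Hecke polynomial has valuation $\sum_{j\in\Sigma_\fp}(k_j-1)$.

We assume from now on that, for every $\fp\mid p$,
\begin{equation}\tag{R}\label{R}
\begin{gathered}
\rbar|_{I_\fp}\simeq\begin{pmatrix}1&*\\0&\prod_{j\in\Sigma_\fp}\omega_j^{-c_j}\end{pmatrix}\otimes\prod_{j\in\Sigma_\fp}\omega_j^{-s_j}\quad\text{with }4\leq c_j\leq p-4,\\
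\text{and $\rbar|_{G_{F_\fp}}$ has exactly one Serre weight in the sense of \cite{BDJ}.}
\end{gathered}
\end{equation}
The label stands for `regular'. The second condition says that the extension class avoids $[F_\fp:\Q_p]$ hyperplanes \cite[Proposition 3.2]{Le}. The Serre weight is $\sigma=\bigotimes_j\Sym^{c_j-1}\F^2\otimes\det^{s_j}$. We put
\[
m=\dim_\F S(\sigma)\qquad\text{and}\qquad e_j=p-c_j .
\]

\subsection{Ghost indices}
An \emph{index} is a pair $\iota=(n,\ve)\in\Z_{\geq0}^\Sigma\times\{0,1\}^\Sigma$. Given $\iota$ and $k\in\cO^\Sigma$, there are unique $M_j,N_j\in\cO$ with
\begin{equation}\label{eq:MN}
N_j-M_j=k_j-2-2n_j,\qquad N_j=pM_{j+1}+(2\ve_j-1)e_j .
\end{equation}
Note that $N_j$ is a unit. For $\fp\mid p$ we define
\begin{equation}\label{eq:Delta}
\Delta_{\iota,\fp}(k)=\prod_{j\in\Sigma_\fp}p^{n_j}(pM_{j+1})^{\ve_j}\prod_{i=1}^{n_j}\frac{M_j-i}{N_j+i},
\qquad
\chi_{\iota,\fp}=\prod_{j\in\Sigma_\fp}\omega_j^{n_j+\ve_je_j}.
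\end{equation}

\begin{definition}
Let $k$ be a classical weight. The index $\iota$ is \emph{old} in weight $k$ if $\chi_{\iota,\fp}=\prod_{j\in\Sigma_\fp}\omega_j^{s_j-t_j}$ for all $\fp$ and
\[
M_j\in\Z,\qquad n_j<M_j,\qquad n_j\leq k_j-2\qquad\text{for all }j.
\]
\end{definition}

For an old index $N_j$ is a positive integer, and $\Delta_{\iota,\fp}(k)$ is a non-zero rational number. For any $\iota$ and $k$ we consider the `non-resonance' condition
\begin{equation}\tag{NR}\label{NR}
v_p(N_j-i)\leq |i|/4\qquad\text{for all $j\in\Sigma$ and all integers }i\neq N_j .
\end{equation}

It will be useful to split \eqref{eq:MN} in two. Put $n_j^*=k_j-2-n_j$ and define $A_j,B_j,A_j^*,B_j^*$ by
\begin{equation}\label{eq:AB}
A_j+n_j=B_j=pA_{j+1}-\ve_je_j,\qquad A_j^*+n_j^*=B_j^*=pA_{j+1}^*-(1-\ve_j)e_j .
\end{equation}
Then $M_j=A_j^*-A_j$ and $N_j=B_j^*-B_j$. The numbers $A_j$ and $B_j$ are rational and independent of $k$. The inequalities satisfied by an old index are
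\begin{equation}\label{eq:interlace}
A_j\leq B_j<A_j^*\leq B_j^* .
\end{equation}

\subsection{Statement of results}

\begin{theorem}\label{thm:main}
Assume \eqref{R} and let $k$ be any classical weight.
\begin{enumerate}
\item[(a)] The dimension of $S_k$ is $m$ times the number of old indices in weight $k$.
\item[(b)] For each old index $\iota$ satisfying \eqref{NR} there is a Hecke-stable subspace of $S_k$ of dimension $m$ on which, for every $\fp\mid p$, all eigenvalues of $T_\fp$ have valuation $v_p(\Delta_{\iota,\fp}(k))$. The sum of these subspaces is direct.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:sheets} extends part (b) to overconvergent forms of $p$-adic weight. To measure how much of $S_k$ is covered, put
\[
h=\Big\lfloor\tfrac14\min_j\min(c_j,p-c_j)\Big\rfloor\geq1 .
\]

\begin{corollary}\label{cor:range}
\leavevmode
\begin{enumerate}
\item[(a)] If $k_j\leq p^{h+1}/2$ for all $j$, then the slopes of $T_\fp$ on $S_k$ are exactly the numbers $v_p(\Delta_{\iota,\fp}(k))$ for $\iota$ old, each repeated $m$ times. In particular they are integers. Apart from the multiplicity $m$, they depend on $\rbar$ and the level only through $\sigma$.
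\item[(b)] As $k\to\infty$ through parallel weights with $S_k\neq0$, Theorem \ref{thm:main} determines all but a proportion at most $3[F:\Q]p^{-h}+o(1)$ of the slopes.
\end{enumerate}
\end{corollary}

\begin{exQ}
Take $F=\Q$, $s=t=0$ and $k=c+1+(p-1)y$. Up to units, the indices $(0,0)$, $(c-1,1)$ and $(p-1,0)$ give
\[
1,\qquad p^c(y-1)\cdots(y-c),\qquad p^{p-2}\frac{(y-2)\cdots(y-p)}{y-1}.
\]
These are the first three ratios $g_i/g_{i-1}$ of the ghost series. The third has negative valuation when $y$ is $p$-adically very close to $1$. So some condition like \eqref{NR} is necessary.
\end{exQ}

\begin{exI}
Let $p=17$ be inert in a real quadratic field. Take $c=(8,8)$, $s=t=0$ and $k=(313,313)$. There are five old indices. One has $n=\ve=0$. The other four have $M=(18,18)$, and each $(n_j,\ve_j,N_j)$ is either $(16,0,297)$ or $(7,1,315)$. The corresponding factors in \eqref{eq:Delta} have valuations $16$ and $9$. Thus the slopes on $S_k$ are $0,18,25,25,32$, each repeated $m$ times.
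\end{exI}

Our strategy is as follows. The numbers $M_j$, $N_j$ and $k_j-1$ are, up to a shift by $1$, the exponent differences of a hypergeometric equation at $0$, $\infty$ and $1$. The first relation in \eqref{eq:MN} says that this equation has a polynomial solution. The second allows us to glue the $j$-th equation near $\infty$ to the Frobenius pullback of the next one near $0$. Under \eqref{NR} the gluing matrix is so close to the Frobenius matrix of $\rbar|_{G_{F_\fp}}$ that we obtain a lift of this representation. The polynomial solutions form a crystalline period of the lift. Its Frobenius eigenvalue is the ratio of their extreme coefficients, which is \eqref{eq:Delta}. It then remains to count the eigenforms that give rise to these lifts.

\section{Counting indices}\label{sec:count}

\subsection{Proof of Theorem \ref{thm:main}(a)}\label{subsec:dim}
The functor $S$ is exact because $p>3$ is unramified in $F$ \cite[Lemma 1.1]{Tay}. The image of $\rbar$ is irreducible and has order divisible by $p$, so by Dickson's theorem $\rbar$ stays absolutely irreducible over $F(\zeta_p)$. The weight part of Serre's conjecture \cite{GK,GLS} therefore applies, and $S(\sigma')=0$ for every Serre weight $\sigma'\neq\sigma$. Hence
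\begin{equation}\label{eq:mult}
\dim_E S(V)=m\cdot[\overline V:\sigma].
\end{equation}
The multiplicity is a product over $\fp$, so we treat one prime, with residue field $\F_q$ and $\Sigma_\fp=\{0,\dots,f-1\}$.

For a semisimple element of $\GL_2(\F_q)$, let $x_0,y_0$ be the Teichm\"uller lifts of the eigenvalues, and put $x_j=x_0^{p^j}$ and $y_j=y_0^{p^j}$. The projective cover of $\sigma$ has Brauer character
\begin{equation}\label{eq:proj}
\St\cdot\prod_j(x_j^{-e_j}+y_j^{-e_j})(x_jy_j)^{s_j},
\end{equation}
where $\St$ is the Steinberg character (see \cite[Chapter 10]{Hum} and \cite[Section 3]{BrP}). Also $2\St=\Ind_{T}1-\Ind_{T'}1$, where $T$ is a split torus and $T'$ a non-split one. So $2[\overline V:\sigma]$ is the number of monomials
\[
\prod_jx_j^{n_j+\ve_je_j+t_j-s_j}y_j^{n_j^*+(1-\ve_j)e_j+t_j-s_j}\qquad(n_j,n_j^*\geq0,\quad n_j+n_j^*=k_j-2)
\]
that are trivial on $T$, minus the number that are trivial on $T'$.

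Define rational numbers $\vartheta_j$, periodic in $j$, by $p\vartheta_{j+1}-\vartheta_j=s_j-t_j$. A monomial is trivial on $T$ exactly when \eqref{eq:AB}, for $0\leq j<f$, has a solution in pairs $\pi_j=(A_j,A_j^*)\in(\vartheta_j+\Z)^2$ with $\pi_f=\pi_0$. It is trivial on $T'$ exactly when there is a solution with $\pi_f=\pi_0'$, where the prime reverses a pair. In both cases the solution is unique.

Given $\pi_j$ and $\pi_{j+1}$, let $\mathcal K_j(\pi_j,\pi_{j+1})$ be the number of $\ve_j$ for which \eqref{eq:AB} yields $n_j,n_j^*\geq0$ with sum $k_j-2$. This kernel is unchanged when both pairs are reversed. Half the difference of our two counts is thus the trace of $\mathcal K_0\cdots\mathcal K_{f-1}$ on antisymmetric functions:
\[
[\overline V:\sigma]=\sum_{\pi}\prod_j\big(\mathcal K_j(\pi_j,\pi_{j+1})-\mathcal K_j(\pi_j',\pi_{j+1})\big).
\]
Here $\pi$ runs over periodic sequences with $A_j<A_j^*$ for all $j$, and only finitely many terms are non-zero. For such a sequence $B_j<B_j^*$. So the $j$-th factor counts the $\ve_j$ with $A_j\leq B_j$ and $A_j^*\leq B_j^*$, less those with $A_j^*\leq B_j$. What remains is \eqref{eq:interlace}. \qed

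This count is a case of the Chastkofsky--Jantzen formula \cite[Chapter 10]{Hum}.

\subsection{Proof of Corollary \ref{cor:range}}
We assume Theorem \ref{thm:main}. For an old index we have $N_j\leq k_j-2+M_j$ and $pM_j\leq N_{j-1}+p$. Hence $\max N_j<\frac p{p-1}\max k_j$. Suppose that $i$ violates \eqref{NR}, and put $v=v_p(N_j-i)$. Then $i\equiv\pm e_j\bmod p$ and $|i|<4v$, so $v\geq h+1$. Therefore
\[
N_j\geq p^v-4v\geq p^{h+1}-4(h+1)>\frac p{p-1}\cdot\frac{p^{h+1}}2 .
\]
This proves (a).

For (b), put $d=[F:\Q]$ and fix $\ve$. The sums $A_j+A_j^*$ depend only on $k$. So the old indices correspond to the $M\in\Z^\Sigma$ in one class modulo $2$ that satisfy $|N_j-M_j|\leq k-2<N_j+M_j$. Up to a bounded shift of its faces, this region is the dilate by $k$ of a bounded polytope with interior point $(1/p,\dots,1/p)$. It contains $Ck^d+O(k^{d-1})$ such $M$, with $C>0$.

A given pair $(j,i)$ with $i\equiv(2\ve_j-1)e_j\bmod p$ violates \eqref{NR} only for $M_{j+1}$ in one class modulo $p^{\lfloor|i|/4\rfloor}$. This accounts for a proportion $p^{-\lfloor|i|/4\rfloor}+O(1/k)$, uniformly in $i$. Only $|i|=O(\log k)$ can occur. For each $j$ the sum over $i$ is at most $2p^{-h}/(1-p^{-2})+o(1)$. \qed

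\subsection{A bound on the ghost slopes}

\begin{lemma}\label{lem:bound}
If $\iota$ is old in weight $k$, then $v_p(\Delta_{\iota,\fp}(k))<\frac12\sum_{j\in\Sigma_\fp}(k_j-2)$.
\end{lemma}
\begin{proof}
The product $\prod_i(N_j+i)$ is divisible by $n_j!$, and $M\binom{M-1}{n}$ divides $\mathrm{lcm}(1,\dots,M)$. So the left side is at most $\sum(n_j+1+\log M_j/\log p)$. By \eqref{eq:MN} the right side is
\[
\sum_j\Big(n_j+\frac{N_{j-1}-M_j}2\Big)\geq\sum_j\Big(n_j+\frac{(p-1)(M_j-1)+3}2\Big).\qedhere
\]
\end{proof}

\section{Hypergeometric equations}\label{sec:hyp}

\subsection{Solutions at $0$ and $\infty$}
Let $\theta=x\frac d{dx}$. For parameters $a,a',b,b'$, consider the operator $\nabla=\theta-H$ on column vectors, where
\[
H=\begin{pmatrix}b&0\\0&b'\end{pmatrix}+\frac1{(b-b')(x-1)}\begin{pmatrix}b-a'\\a'-b'\end{pmatrix}\begin{pmatrix}b-a&b'-a\end{pmatrix}.
\]
Suppose that $\Psi$ satisfies $(\theta-a)(\theta-a')\Psi=x(\theta-b)(\theta-b')\Psi$, and put
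\[
Y=\frac1{b-b'}\begin{pmatrix}(b-a')(\theta-b')\Psi\\(a'-b')(\theta-b)\Psi\end{pmatrix}.
\]
Then $(b-a)Y_1+(b'-a)Y_2=(x-1)(\theta-b)(\theta-b')\Psi$, which shows that $\nabla Y=0$. Moreover $Y_1+Y_2=(\theta-a')\Psi$.

Put $Q=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Substituting the usual series for $\Psi$ gives the fundamental solutions
\begin{equation}\label{eq:fund}
P_\infty(x)\diag(x^b,x^{b'})\qquad\text{and}\qquad Q^{-1}P_0(x)\diag(x^a,x^{a'})
\end{equation}
of $\nabla$, with the following coefficients. In the first column of $P_\infty$, the coefficients of $x^{-l}$ in the two entries are
\begin{equation}\label{eq:Pinf}
\frac{(a-b)_l(a'-b)_l}{l!\,(b'-b)_l}\qquad\text{and}\qquad(b'-a')\frac{(a-b)_l(a'-b+1)_{l-1}}{(l-1)!\,(b'-b)_{l+1}} .
\end{equation}
The second column is obtained by exchanging $b$ with $b'$ and exchanging the two entries. The coefficient of $x^l$ in $P_0$ is
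\begin{equation}\label{eq:P0}
\begin{pmatrix}
\dfrac{(a-b)_l(a-b')_l}{l!\,(a-a')_l}&(b-b')\dfrac{(a'-b+1)_{l-1}(a'-b'+1)_{l-1}}{(l-1)!\,(a'-a+1)_l}\\[3ex]
\dfrac{b'-a'}{b'-b}\cdot\dfrac{(a-b)_{l+1}(a-b')_l}{l!\,(a-a')_{l+1}}&\dfrac{(a'-b+1)_l(a'-b')_l}{l!\,(a'-a+1)_l}
\end{pmatrix}.
\end{equation}
Here $l\geq0$, and the expressions containing $(l-1)!$ are zero for $l=0$.

Given $\iota$ and $k$, we choose the parameters
\begin{equation}\label{eq:params}
(a_j,a_j'+1)=\begin{cases}(A_j,A_j^*)&\ve_{j-1}=0,\\(A_j^*,A_j)&\ve_{j-1}=1,\end{cases}
\qquad
(b_j,b_j')=\begin{cases}(B_j,B_j^*)&\ve_j=0,\\(B_j^*,B_j)&\ve_j=1,\end{cases}
\end{equation}
and write $\nabla_j$, $P_{0,j}$, $P_{\infty,j}$ for the resulting objects. Then $b_j'-b_j=\pm N_j$ is a unit, and \eqref{eq:AB} gives
\begin{equation}\label{eq:match}
b_j=pa_{j+1},\qquad b_j'=pa_{j+1}'+c_j,\qquad b_j+b_j'-a_j-a_j'=k_j-1 .
\end{equation}

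\subsection{Good weights}\label{subsec:good}
Fix an index $\iota$.

\begin{definition}
A point $k\in\cO^\Sigma$ is \emph{good} for $\iota$ if \eqref{NR} holds and it is of one of the following types.
\begin{enumerate}
\item[(I)] For all $j$, we have $N_j\notin\Z$ and $k_j\notin\{2,\dots,n_j+1\}$.
\item[(II)] The weight $k$ is classical and $\iota$ is old.
\end{enumerate}
\end{definition}

In type I we also have $M_j\notin\Z$, by \eqref{eq:MN}. Let $\Omega_0$ be the connected affinoid on which $|k_j^p-k_j|=1$ for all $j$. All its points are of type I, because $v_p(N_j-i)\leq1$ there, with equality only if $i\equiv\pm e_j\bmod p$.

We join an arbitrary good $k\in\cO^\Sigma$ to $\Omega_0$ along the line $k(y)_j=k_j+(p-1)y$. On this line $A_j,B_j$ are constant, while $A_j^*$ increases by $y$ and $B_j^*$ by $py$. With $\cO$ fixed, put
\[
\mathscr Y=\{y:\ |y|\leq1\text{ and }|y-z|\geq|z|\text{ for all }z\in\cO\}.
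\]
Adding an element of $\mathscr Y$ does not increase the valuation of an element of $\cO$, and $\mathscr Y\cap\cO=\{0\}$. So $k(y)$ is of type I for all non-zero $y\in\mathscr Y$. The set $\mathscr Y\cap\{|y|\geq|p|^i\}$ is the closed unit disc minus finitely many open discs. It is therefore a connected affinoid. Its image meets $\Omega_0$, at the $y$ whose reduction is not in $\F$.

Choose non-zero $y_1,y_2,\ldots\in\mathscr Y$ tending to $0$ in a fixed finite extension $E'$ of $E$. For instance, take $y_i=p^iy_0$ with $y_0$ a unit whose reduction is not in $\F$. A \emph{good family} is a Banach algebra $\Lambda$, with the supremum norm, of one of two kinds:
\begin{itemize}
\item the functions on a reduced affinoid of weights of type I;
\item the continuous $E'$-valued functions on a set $\{k(0),k(y_1),k(y_2),\dots\}$ as above.
\end{itemize}
The second kind is needed because good weights do not form an open set.

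\subsection{The basic estimate}
From now on $x=-u/p$, and $\varphi$ is the substitution $u\mapsto u^p$.

\begin{lemma}\label{lem:est}
For a good family $\Lambda$, the coefficients of $P_{\infty,j}$ and $P_{0,j}$ define elements of $\Lambda$. If $u$ is given valuation $1/2$, the series
\[
P_{\infty,j}-1\qquad\text{and}\qquad\diag(1,u^{c_j})\,\varphi(P_{0,j+1})\diag(1,u^{-c_j})-1
\]
converge and have valuation at least $1/2$.
\end{lemma}
\begin{proof}
We first bound the terms at a point of type I. The numerators in \eqref{eq:Pinf} and \eqref{eq:P0} are integral. If we remove a factor of largest valuation from $(z)_l$ or $(z)_{l+1}$, the remaining product has valuation at most $v_p(l!)\leq l/10$.

In $P_{\infty,j}$ the factors of the denominator, other than the factorial, are $\pm(N_j-i)$ with $|i|\leq l$. They are units if $l\leq3$. For $l\geq4$, \eqref{NR} shows that the term in $x^{-l}$ has valuation at least $l/2-l/4-2v_p(l!)$. In all cases with $l\geq1$ the valuation is at least $\max(1/2,l/20)$.

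In the second series, the $l$-th term is a coefficient from \eqref{eq:P0} times $\pm p^{-l}u^\lambda$. Here $\lambda$ is $pl$ on the diagonal, $pl+c_j$ below it, and $pl-c_j$ above it. By \eqref{eq:match}, the factors of the Pochhammer symbol in the denominator are $\pm(N_j-i)/p$ with $|i|\leq\lambda$. So the term has valuation at least
\[
\frac\lambda2-l-2v_p(l!)-\Big(\frac\lambda4-1\Big)\geq\frac\lambda4+1-\frac{6l}5 .
\]
For $l=0$ only $\lambda=c_j$ occurs, and the bound is at least $2$. For $l\geq1$ we have $\lambda\geq11l-7$, so the bound is at least $(31l-15)/20$.

It remains to see that each coefficient is regular at $y=0$ when $k(0)$ is of type II; the same bounds then hold there by continuity. At most one factor of a denominator vanishes at $y=0$, and it has a simple zero. We use \eqref{eq:interlace} to check that the numerator then vanishes too. We drop the subscript $j$, and note that $0\leq n<M$ and $0\leq n^*<N$.

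In \eqref{eq:Pinf}, a denominator vanishes only if $b=B^*$, with $l>N$ in the first entry or $l\geq N$ in the second. If $a=A^*$, then $(a-b)_l=(-n^*)_l=0$. If $a'+1=A^*$, then $(a'-b)_l$ and $(a'-b+1)_{l-1}$ vanish for $l\geq n^*+2$. This leaves the second entry with $l=N=n^*+1$, and there $b'=a'$. The other column is symmetric.

In the first column of \eqref{eq:P0}, a denominator vanishes only if $a=A$, with $l\geq M$ in the top entry or $l\geq M-1$ in the bottom one. Both numerators contain $(-n)_l$. This leaves the bottom entry with $l=n=M-1$. There, either $b=B$ and $(a-b)_{l+1}=0$, or $b'=B=a'$. In the second column, a denominator vanishes only if $a'+1=A$ and $l>M$. Then $l\geq n+2$, and both numerators vanish.
\end{proof}

\subsection{The polynomial solution}
Let $\mathbf s_j$ be column number $1+\ve_{j-1}$ of the matrix $Q^{-1}P_{0,j}\diag(u^{a_j},u^{a_j'})$.

\begin{lemma}\label{lem:poly}
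In a good family, $u^{-B_j}\mathbf s_j$ is a polynomial in $1/x$ that does not vanish at $x=1$. Moreover $\mathbf s_j$ is $\gamma_j$ times column number $1+\ve_j$ of $P_{\infty,j}\diag(u^{b_j},u^{b_j'})$, where
\[
\gamma_j^{-1}=\pm p^{n_j}\Big(\frac{pM_j}{N_j}\Big)^{\ve_{j-1}}\prod_{i=1}^{n_j}\frac{M_j-i}{N_j+i}.
\]
\end{lemma}
\begin{proof}
Since $A-B=-n$, the relevant column of \eqref{eq:P0} terminates, and $u^{-B}\mathbf s$ is a polynomial in $1/x$. If $N\notin\Z$, a solution of this shape is unique up to a scalar. So $\mathbf s$ is proportional to the stated column. The top row of \eqref{eq:P0} shows that the sum of the entries of $\mathbf s$ is
\[
\pm\Big(\frac N{pM}\Big)^{\ve_{j-1}}u^A\sum_{l=0}^n\frac{(-n)_l(-n-N)_l}{l!\,(1-M)_l}x^l .
\]
Its coefficient of $u^B$ is $\gamma_j$, which gives the formula in type I. Type II follows by continuity. By the Chu--Vandermonde identity, the sum over $l$ at $x=1$ is $(k_j-1-n)_n/(1-M)_n$. This is non-zero at a good weight.
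\end{proof}

\section{Construction of Galois representations}\label{sec:galois}

\subsection{Statement of results}
Fix $\fp\mid p$. Put $L=F_\fp$, $f=[L:\Q_p]$ and $q=p^f$, and identify $\Sigma_\fp$ with $\Z/f$. Let $\rhobar=\rbar|_{G_L}\otimes\prod\omega_j^{s_j}$. Its endomorphisms are scalars, so it has a universal deformation ring $R$. Let $\xi=(\xi_0,\dots,\xi_f)$ be variables.

We write $D_{\rm rig}$ for the $(\varphi,\Gamma)$-module over the Robba ring, and $\cR(\delta)$ for the rank one module attached to a character $\delta$ of $L^\times$. A character is \emph{algebraic} if it is a product of integer powers of the embeddings. Recall that $\Hom(\cR(\delta),\cR(\delta'))$ is zero unless $\delta/\delta'$ is algebraic with non-negative exponents, in which case it is one-dimensional \cite[Section 6.2]{KPX}.

\begin{proposition}\label{prop:galois}
Let $\Lambda$ be a good family for $\iota$, with unit ball $\Lambda^\circ$. There is a continuous representation $\rho:G_L\to\GL_2(\Lambda^\circ[[\xi]])$ with the following properties.
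\begin{enumerate}
\item[(a)] Modulo series of positive valuation, $\rho$ is a deformation of $\rhobar$ to $\F[[\xi]]$. The resulting map $R\to\F[[\xi]]$ is surjective.
\item[(b)] Each specialization $\rho_{k,\xi}$, with $|\xi_i|<1$, is trianguline with a parameter $(\delta_1,\delta_2)$ such that $\delta_1=\chi_{\iota,\fp}$ on $\cO_L^\times$. As a function of $(k,\xi)$, the number $\delta_1(p)$ is $\Delta_{\iota,\fp}(k)$ times a unit of $\Lambda^\circ[[\xi]]$.
\item[(c)] On $1+p\cO_L$ we have $\det\rho_{k,\xi}(z)=\prod_jj(z)^{1-k_j}$.
\item[(d)] None of the characters $\delta_1\delta_2^{-1}\chi_{\rm cyc}^i$, for $i=-1,0,1$, is algebraic. In type I, even the restriction of $\delta_1\delta_2^{-1}$ to $\cO_L^\times$ is not algebraic.
\item[(e)] The pair $(\rho_{k,\xi},\delta_1)$ determines $(n_j,\ve_j)_{j\in\Sigma_\fp}$.
\end{enumerate}
The deformation $\rho_{k,\xi}$ does not depend on the family containing $k$. In type I it depends only on $\xi$ and the parameters \eqref{eq:params}.
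\end{proposition}

\subsection{Period rings}
We use the rings of \cite{FF}. Choose compatible $p$-power roots of $(-p)^{1/(q-1)}$. Their Teichm\"uller lift is an element $u^{1/(q-1)}$ of $\mathbf A_{\inf}=W(\cO_{\mathbf C_p}^\flat)$. Let $\zeta$ be a compatible system of primitive $p$-power roots of unity, and put $\mathbf t=\log[\zeta]$. For $g\in G_L$ and $a\in\frac1{q-1}\Z$ we have
\begin{equation}\label{eq:gu}
g(u^a)=\omega(g)^{(q-1)a}[\zeta]^{a\nu(g)}u^a .
\end{equation}
Here $\nu:G_L\to\Z_p$ is the Kummer cocycle, and $\omega:G_L\to\mu_{q-1}(L)$ satisfies $j\circ\omega=\omega_j$. Let $G_\infty$ be the stabilizer of $u$.

For $r>0$, let $v_r(\sum[z_i]p^i)=\inf(i+r\,v(z_i))$, normalized so that $v_r(u)=r$. This is a valuation, and $v_r\circ\varphi=v_{pr}$. Let $\mathbf B_I$ and $\mathbf B_\circ$ be the completions of $\mathbf A_{\inf}[1/pu]$ for
\[
v_I=\min_{1/2\leq r\leq p/2}v_r\qquad\text{and}\qquad v_\circ=v_{1/2}.
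\]
There are two maps $\mathbf B_I\to\mathbf B_\circ$, the inclusion and $\varphi$. Since $[\zeta]-1\in[\zeta-1]+p\mathbf A_{\inf}$, we have $v_I([\zeta]-1)>1/2$. Hence $v_I(\mathbf t)>1/2$ and $[\zeta]=\exp\mathbf t$. The element $x-1=-(u+p)/p$ generates the kernel of Fontaine's map $\mathbf B_I\to\mathbf C_p$, and $v_r(x-1)\leq0$. Therefore
\begin{equation}\label{eq:t}
\mathbf t/(x-1)\in\mathbf B_I\qquad\text{and}\qquad v_I(\mathbf t/(x-1))>1/2 .
\end{equation}

Let $\mathscr B_I$ and $\mathscr B_\circ$ be the rings of power series in $\xi$ with bounded coefficients in $\mathbf B_I\widehat\otimes_{\Q_p}\Lambda$ and $\mathbf B_\circ\widehat\otimes_{\Q_p}\Lambda$. The valuation of a series is the infimum over its coefficients. Each ring is a product of components indexed by $j\in\Sigma_\fp$, and $\varphi$ maps component $j+1$ to component $j$. A matrix without a subscript stands for the family of its components.

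The next lemma is an approximation argument of a standard kind (compare \cite[Section 7.1]{KL}).

\begin{lemma}\label{lem:triv}
The kernel of $\varphi-1:\mathscr B_I\to\mathscr B_\circ$ is $\Lambda^\circ[[\xi]][1/p]$. If $Z$ is a square matrix over $\mathscr B_\circ$ with $v_\circ(Z)>0$, then $(1+Z)\varphi(X)=X$ for some matrix $X$ over $\mathscr B_I$ with $v_I(X-1)>0$.
\end{lemma}
\begin{proof}
We claim that every $z\in\mathbf B_\circ$ has a preimage under $\varphi-1$ with $v_I\geq v_\circ(z)$. It suffices to treat a Teichm\"uller element $[z]$. If $v(z)>0$, take $-\sum_{i\geq0}[z^{p^i}]$. If $v(z)\leq0$, take $[z^{1/p}]Y$, where $Y\in\mathbf A_{\inf}$ solves $\varphi(Y)-[z^{1/p-1}]Y=1$. Such a $Y$ exists by successive approximation modulo powers of $p$, as $\mathbf C_p^\flat$ is algebraically closed.

The kernel of $\varphi-1$ on $\mathbf B_I$ is the ring of global functions on the Fargues--Fontaine curve, which is $\Q_p$. Taking completed tensor products gives the first assertion. It also shows that an element of $\mathscr B_\circ$ of valuation $>\gamma$ has a preimage of valuation $>\gamma$.

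Now let $v_\circ(Z)>\gamma>0$, and choose $Y$ with $Y-\varphi(Y)=Z$ and $v_I(Y)>\gamma$. Then $(1+Y)^{-1}(1+Z)\varphi(1+Y)-1$ has valuation $>2\gamma$. We iterate and take the product of the matrices $1+Y$.
\end{proof}

\subsection{The residual representation}
By \eqref{R} and \cite[Propositions 3.1 and 3.2]{Le}, the covariant \'etale $\varphi$-module of $\rhobar|_{G_\infty}$ has Frobenius matrices of the form $\left(\begin{smallmatrix}*&*\\0&*\end{smallmatrix}\right)\diag(1,u^{c_j})$, with all three stars in $\F^\times$. A constant change of basis turns them into $\diag(\bar\tau_j,\bar\tau_j'u^{c_j})Q$, with $\bar\tau_j=1$ for $j\neq0$. We deform these matrices by setting
\[
\tau_0=[\bar\tau_0](1+\xi_f),\qquad\tau_j=1\quad(j\neq0),\qquad\tau_j'=[\bar\tau_j'](1+\xi_j)\quad(0\leq j<f),
\]
and $D_j=\diag(\tau_j,\tau_j'u^{c_j})$.

There is an upper triangular matrix $W$ over $(\mathbf A_{\inf}\otimes_{\Z_p}W(\F))[[\xi]]$, invertible over $\mathscr B_I$, with
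\begin{equation}\label{eq:W}
\varphi(W_{j+1})=W_jD_jQ\qquad\text{and}\qquad v_\circ(W^{-1})>-1/2 .
\end{equation}
Indeed, define $\beta_j$ by $p\beta_{j+1}=\beta_j+c_j$, so that $0<\beta_j<1$. By Lang's theorem we may take the diagonal entries of $W_j$ to be a unit and a unit times $u^{\beta_j}$. The remaining entry must solve a system $\varphi(z_{j+1})-\tau_j'u^{c_j}z_j=z_j'$ with integral right side. Modulo $(p,\xi)$, any such system defines a non-zero finite free $\cO_{\mathbf C_p}^\flat$-algebra, and so has a solution. We conclude by successive approximation.

\begin{lemma}\label{lem:residual}
For $g\in G_L$ there is $C_g\in\GL_2(W(\F)[[\xi]])$ with $v_\circ(Wg(W)^{-1}-C_g)>0$. The reductions $\overline C_g$ form a deformation of $\rhobar$, and the map $R\to\F[[\xi]]$ is surjective.
\end{lemma}
\begin{proof}
Put $\Xi=Wg(W)^{-1}$. By \eqref{eq:W} we have $(1+Z)\varphi(\Xi)=\Xi$, where $Z=W(g(D)D^{-1}-1)W^{-1}$ has positive valuation. Apply Lemma \ref{lem:triv} with coefficients $W(\F)[1/p]$. It gives $\Xi=XC_g$ with $C_g$ fixed by $\varphi$. The valuation of $C_g$ is an integer greater than $-1/2$, so $C_g$ is integral. The same holds for its inverse. Since $g\mapsto\Xi$ is a continuous cocycle, $\overline C$ is a continuous representation.

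On $G_\infty$, the representation $\overline C$ is the one attached to the \'etale $\varphi$-module with matrices $D_jQ$. So at $\xi=0$ it is isomorphic to $\rhobar$ on $G_\infty$. Semisimple mod $p$ representations of $G_L$ are tame, and hence are determined by their restrictions to $G_\infty$. Moreover $H^1(G_L,\chi)\to H^1(G_\infty,\chi)$ is injective for a mod $p$ character $\chi\neq\overline\chi_{\rm cyc}$ \cite[Lemma 5.4.2]{GLS}. Thus the two representations are isomorphic on $G_L$.

For surjectivity, suppose that a tangent vector $\F[[\xi]]\to\F[\epsilon]/\epsilon^2$ gives the trivial deformation. Let $D_j$ be the matrices at this tangent vector and $\overline D_j$ those at $\xi=0$. There are invertible matrices $Y_j$ of Laurent series in $u$ with
\[
Q\varphi(Y_{j+1})Q^{-1}=\overline D_j^{-1}Y_jD_j .
\]
As $c_j<p-1$, a comparison of pole orders shows that the $Y_j^{\pm1}$ are power series. The left side is a series in $u^p$, so the off-diagonal entries show that $Y_j(0)$ is diagonal. The constant term of the upper right entry then shows that $Y_{j+1}(0)$ is scalar. The constant terms on the diagonal give $\tau_j/\bar\tau_j=\tau_j'/\bar\tau_j'=Y_{j+1}(0)/Y_j(0)$. These ratios are $1$ for $j\neq0$, and their product is $1$. So the tangent vector is zero.
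\end{proof}

\subsection{Proof of Proposition \ref{prop:galois}}
We define a Frobenius $\Phi\varphi:\mathscr B_I^2\to\mathscr B_\circ^2$ by the matrices
\begin{equation}\label{eq:Phi}
\Phi_j=P_{\infty,j}\,D_j\,\varphi(P_{0,j+1})^{-1}Q .
\end{equation}
By Lemma \ref{lem:est}, $\Phi=(1+Z)DQ$ with $v_\circ(Z)\geq1/2$. By \eqref{eq:fund} and \eqref{eq:match},
\begin{equation}\label{eq:horiz}
\nabla_j\circ\Phi_j\varphi=p\,\Phi_j\varphi\circ\nabla_{j+1}.
\end{equation}
We let $g\in G_L$ act on $\mathscr B_I^2$ by $Y\mapsto U_g\,g(Y)$, where
\[
U_g=\sum_{l\geq0}\frac{(\nu(g)\mathbf t)^l}{l!}\nabla^l(1).
\]
The entries of $\nabla^l(1)$ are polynomials over $\Lambda^\circ$ of degree at most $l$ in $1/(x-1)$. By \eqref{eq:t}, the series converges in $\mathscr B_I$ and $v_I(U_g-1)>1/2$.

Let $Y$ be a column of Laurent series in $u$ that converges for $v_{1/2}$ or for $v_{p/2}$. Then $g(Y)=\exp(\nu(g)\mathbf t\theta)Y$, and the Leibniz rule gives
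\begin{equation}\label{eq:taylor}
U_g\,g(Y)=\exp(\nu(g)\mathbf t\nabla)Y .
\end{equation}
Since $\nu(gg')=\nu(g)+\chi_{\rm cyc}(g)\nu(g')$ and $g(\mathbf t)=\chi_{\rm cyc}(g)\mathbf t$, this shows that we have defined an action. It commutes with $\Phi\varphi$ by \eqref{eq:horiz} and the relation $\varphi(\mathbf t)=p\mathbf t$.

(a) By \eqref{eq:W} we have $v_\circ(WZW^{-1})>0$. Lemma \ref{lem:triv} provides $X$ with $(1+WZW^{-1})\varphi(X)=X$. The columns of $W^{-1}X$ are then a basis of $\mathscr B_I^2$ fixed by $\Phi\varphi$. In this basis $g$ acts by
\[
\rho(g)=X^{-1}\cdot WU_gW^{-1}\cdot Wg(W)^{-1}\cdot g(X).
\]
This matrix is fixed by $\varphi$, so its entries lie in $\Lambda^\circ[[\xi]][1/p]$. Each coefficient is continuous in $g$. The third factor is congruent to $C_g$ and the other three are congruent to $1$. Lemma \ref{lem:residual} now proves (a).

After specialization, $\rho_{k,\xi}[1/p]$ is the space of all vectors fixed by $\Phi\varphi$, so it involves no choices. As $\rhobar$ has scalar endomorphisms, a lattice with reduction $\rhobar$ is unique up to scaling. This proves the last two sentences of the proposition.

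(b) By Lemma \ref{lem:poly}, the vectors $\mathbf s_j$ define an element $\mathbf s$ of $\rho_{k,\xi}\otimes_{\Z_p}\mathbf B_I$. By \eqref{eq:Phi}, we have
\[
\Phi_j\varphi(\mathbf s_{j+1})=\tau_j^{1-\ve_j}(\tau_j')^{\ve_j}\gamma_j^{-1}\mathbf s_j .
\]
Since $\nabla_j\mathbf s_j=0$, equations \eqref{eq:gu} and \eqref{eq:taylor} show that $G_L$ acts on $\mathbf s_j$ through $\omega_j^{(q-1)A_j}$. This character is $\chi_{\iota,\fp}$ by \eqref{eq:AB}.

The Frobenius relation continues $\mathbf s$ to all $r>0$. So $\mathbf s$ lies in $D_{\rm cris}(\rho_{k,\xi}\otimes\chi_{\iota,\fp}^{-1})$ \cite[Section 3]{Ber}. Its $\varphi^f$-eigenvalue is $\prod\gamma_j^{-1}$ times a unit, hence $\Delta_{\iota,\fp}(k)$ times a unit. As $\mathbf s_j$ is regular and non-zero at $x=1$, the period lies in $\mathrm{Fil}^0$ but not in $\mathrm{Fil}^1$ at every embedding. It therefore generates a saturated rank one submodule of $D_{\rm rig}$, whose character is unramified and sends $p$ to the eigenvalue \cite{Nak,KPX}. This proves (b).

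(c) Taking the trace of $H$ gives $\det P_{\infty,j}=(1-1/x)^{k_j-1}$ and $\det P_{0,j}=(1-x)^{k_j-1}$. These series satisfy the bounds of Lemma \ref{lem:est} on the whole polydisc $|k_j|\leq1$. The same construction in rank one thus extends $\det\rho$ analytically to that polydisc.

For $k\in\Z_{\geq2}^\Sigma$, the elements $u^{a_j+a_j'}(1-x)^{k_j-1}$ form a period as in (b), and they vanish to order $k_j-1$ at $x=1$. So the character is a tame twist of a crystalline character with weights $1-k_j$. This proves (c) for a Zariski dense set of $k$, and hence for all $k$.

(d) Suppose that one of the characters in (d) is algebraic on $\cO_L^\times$. By (b) and (c), the $k_j$ are integers and $\delta_1\delta_2^{-1}=\prod j^{k_j-1}$ on $\cO_L^\times$. On roots of unity, $\delta_1\delta_2=\prod\omega_j^{-c_j}$. Using \eqref{eq:MN} we find
\[
1=\prod_j\omega_j^{2n_j+2\ve_je_j+c_j-k_j+1}=\prod_j\omega_j^{p-1+M_j-pM_{j+1}}=\omega_0^{(1-q)M_0},
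\]
where all exponents are integers. So $M_0\in\Z$, which excludes type I. In type II, the valuation of $\delta_1\delta_2^{-1}\chi_{\rm cyc}^i(p)$ is $2v_p(\Delta_{\iota,\fp}(k))$. If this character were algebraic, the valuation would be $\sum(k_j-1+i)$. That contradicts Lemma \ref{lem:bound}.

(e) By (d), the pair determines each $\mathbf s_j$ up to a scalar. The coordinates of $\mathbf s_j$ in a basis of the lattice $\rho_{k,\xi}$ are $X_j^{-1}W_j\mathbf s_j$. By \eqref{eq:W}, both entries in the top row of $W_j$ are units modulo $u^{1/p}$. By Lemmas \ref{lem:est} and \ref{lem:poly}, $\gamma_j^{-1}u^{-B_j}\mathbf s_j$ differs from a standard basis vector by a polynomial of positive $v_\circ$-valuation. So for $r$ slightly larger than $1/2$,
\[
v_r(X_j^{-1}W_j\mathbf s_j)=v_p(\gamma_j)+rB_j .
\]
Hence the $B_j$ are determined. By \eqref{eq:AB}, the class of $B_j$ modulo $p$ determines $\ve_j$, and we then recover all the $A_j$ and $n_j$. \qed

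\section{Counting eigenforms}\label{sec:eigen}

\subsection{Recollection of eigenvarieties}
For $\fp\mid p$, consider the triples $(r,\delta_1,\delta_2)$ where $r$ is a deformation of $\rbar|_{G_{F_\fp}}$ that is trianguline with regular parameter $(\delta_1,\delta_2)$, in the sense of \cite{BHS}. The property in Proposition \ref{prop:galois}(d) implies regularity. The Zariski closure of these triples is the trianguline variety $\mathscr X_\fp$. By \cite[Th\'eor\`eme 2.6]{BHS}, they form a Zariski open subset of $\mathscr X_\fp$. On this subset the weight map, which restricts $\delta_1,\delta_2$ to the units, is smooth of relative dimension $[F_\fp:\Q_p]+1$. (We have removed the three framing variables.) At every point of $\mathscr X_\fp$ we have
\begin{equation}\label{eq:hom}
\Hom(\cR(\delta_1),D_{\rm rig}(r))\neq0,
\end{equation}
because this condition is Zariski closed \cite{KPX}. Put $\mathscr X=\prod_\fp\mathscr X_\fp$.

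Let $\mathscr W$ be the space of characters $\kappa$ of $\cO_p^\times$. Let $S^\dagger_\kappa$ be the space of overconvergent forms on $\mathsf D^\times$ of weight $(\kappa,\psi\kappa^{-1})$, level $U^p$ and central character $\psi$, localized at $\rbar$. A classical weight $k$ corresponds to $\kappa=\prod j^{-t_j}$. Let $\cE\to\mathscr W$ be the eigenvariety \cite{Buz}. The \emph{multiplicity} of a point is the dimension of its generalized eigenspace in $S^\dagger_\kappa$. We use three standard facts.
\begin{enumerate}
\item[(E1)] The weight and the eigenvalue of $\prod U_\fp$ define a finite map $\cE\to\mathscr W\times\mathbf G_m$. The multiplicities are the lengths of the fibers of a coherent sheaf on $\cE$ that is flat over $\mathscr W$.
\item[(E2)] There is a morphism $\cE^{\rm red}\to\mathscr X$ given by the Galois representation, with $\delta_1=\kappa$ on the units and $\delta_1(p)$ equal to the eigenvalue of $U_\fp$. Indeed, classical points of small slope are Zariski dense, and they map to regular triples by local-global compatibility \cite{Ski}.
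\item[(E3)] Suppose that $\kappa^2\psi^{-1}=\prod j^{k_j-2}$ on $1+p\cO_p$, for integers $k_j\geq2$ of any parities. The forms with polynomial values make up a subspace $S_\kappa^{\rm cl}\subset S_\kappa^\dagger$ of Iwahori level, on which every $U_\fp$ is invertible. On finite slope parts, it is the common kernel of the theta operators $S_\kappa^\dagger\to S^\dagger_{\kappa j^{1-k_j}}$ \cite{Jon}. These operators replace $\delta_1$ by $\delta_1j^{1-k_j}$. The Atkin--Lehner operator at $p$ identifies $S_\kappa^{\rm cl}$ with $S_{\kappa^*}^{\rm cl}$, where $\kappa^*=\psi\kappa^{-1}\prod j^{k_j-2}$, and preserves Galois representations.
\end{enumerate}

\subsection{Statement of results}
Given $\iota$ and $k$, let $\kappa_\iota(k)\in\mathscr W$ be the character equal to $\prod_\fp\chi_{\iota,\fp}\prod_j\omega_j^{-s_j}$ on roots of unity and to $\prod_jj^{(k_j-2-w)/2}$ on $1+p\cO_p$. If $\iota$ is old, this is the classical weight $k$.

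At each $\fp$, twist $(\rho_{k,\xi},\delta_1,\delta_2)$ by the character that is trivial on $p$ and equal to $\kappa_\iota(k)\chi_{\iota,\fp}^{-1}$ on the units. By Proposition \ref{prop:galois}, this gives a map from an open polydisc $\mathbf D$, of dimension $\sum_\fp([F_\fp:\Q_p]+1)$, to the fiber of $\mathscr X$ where $\delta_1=\kappa_\iota(k)$ and $\delta_1\delta_2=\psi\chi_{\rm cyc}^{-1}$ on the units. We call the image the \emph{sheet} of $\iota$ in weight $k$. Let $m_\iota(k)$ be the total multiplicity of the points of $\cE$ that map to it.

\begin{theorem}\label{thm:sheets}
If $k$ is good for $\iota$, then $m_\iota(k)=m$. Thus $S^\dagger_{\kappa_\iota(k)}$ has a Hecke-stable subspace of dimension $m$ on which each $U_\fp$ has slope $v_p(\Delta_{\iota,\fp}(k))$. Distinct indices give linearly independent subspaces.
\end{theorem}

The last assertion is Proposition \ref{prop:galois}(e). For the first, we show that $m_\iota(k)$ does not depend on $k$, use twins to reduce to $n=0$, and compute in weight two.

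\subsection{Changing the weight}

\begin{lemma}\label{lem:open}
Let $\Omega$ be a reduced affinoid of weights of type I, or a single good weight. Let $\mathscr X_\Omega$ be the pullback of $\mathscr X$ to $\Omega$. Then $\Omega\times\mathbf D\to\mathscr X_\Omega$ is an open and closed immersion.
\end{lemma}
\begin{proof}
We may work at one prime and undo the twist. By Proposition \ref{prop:galois}(a), there are elements of $R$ whose pullbacks are the $\xi_i$ up to series of positive valuation. These pullbacks define an automorphism of $\Omega\times\mathbf D$ over $\Omega$. So our map is a section of a separated morphism, and hence a closed immersion. By Proposition \ref{prop:galois}(d), it lands in the locus where $\mathscr X_\Omega\to\Omega$ is smooth of relative dimension $\dim\mathbf D$. It is therefore also open.
\end{proof}

\begin{proposition}\label{prop:const}
The number $m_\iota=m_\iota(k)$ is the same for all $k$ that are good for $\iota$.
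\end{proposition}
\begin{proof}
Let $\Omega$ be a connected affinoid of weights of type I. By Lemma \ref{lem:open}, the points on the sheets of $\iota$ form an open and closed subset of $\cE\times_{\mathscr W}\Omega$. Their slopes are bounded, by Proposition \ref{prop:galois}(b). By (E1), this subset is finite over $\Omega$ and $m_\iota(k)$ is constant on $\Omega$.

Now let $k$ be any good weight, and use the notation of Section \ref{subsec:good}. We have just seen that each $m_\iota(k(y_i))$ equals the constant value on $\Omega_0$. It remains to show that $m_\iota(k(y_i))=m_\iota(k)$ for large $i$.

The slopes involved are bounded. By (E1), as $i\to\infty$ the points of $\cE$ of weight $\kappa_\iota(k(y_i))$ and bounded slope converge to the points of weight $\kappa_\iota(k)$, and their multiplicities add up in the limit. So it suffices to consider a convergent sequence $z_i\to z$ of such points, with $i$ in an infinite set, and to prove the following two statements.

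\emph{If every $z_i$ lies on the sheet, then so does $z$.} The $z_i$ have bounded degree over $\Q_p$. By Lemma \ref{lem:open}, so do their parameters in $\mathbf D$. These parameters therefore lie in a compact set, and a subsequence converges in $\mathbf D$. Proposition \ref{prop:galois}, for the family of continuous functions, shows that the map $(k(y),\xi)\mapsto(\rho,\delta_1,\delta_2)$ is continuous. So $z$ lies on the sheet.

\emph{If $z$ lies on the sheet, then so does $z_i$ for large $i$.} Let $\xi$ be the parameter of $z$. By smoothness, the image of $z$ has a neighborhood in $\mathscr X$ that is the product of a neighborhood of its weight and a polydisc. For large $i$, the polydisc in weight $k(y_i)$ contains the image of $z_i$. By continuity, it also contains the point of the sheet with parameter $\xi$. Being connected, it lies in the sheet by Lemma \ref{lem:open}.
\end{proof}

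\subsection{Changing the index}

\begin{lemma}\label{lem:classical}
If $k\in\Z_{\geq2}^\Sigma$ is good for $\iota$, then the generalized eigenspace of each point on the sheet lies in $S^{\rm cl}_{\kappa_\iota(k)}$.
\end{lemma}
\begin{proof}
Otherwise (E2), (E3) and \eqref{eq:hom} give a non-zero map $\cR(\delta_1j^{1-k_j})\to D_{\rm rig}(r)$ for some $j$. The source has no non-zero map to $\cR(\delta_1)$, since $1-k_j<0$. It has none to $\cR(\delta_2)$, by Proposition \ref{prop:galois}(d). This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:twin}
Let $\iota=(n,\ve)$ and $\iota^*=(n^*,1-\ve)$ be indices with $|n_j-n_j^*|\leq1$ for all $j$. Then $k=n+n^*+2$ is of type I for both, and $m_\iota=m_{\iota^*}$.
\end{proposition}
\begin{proof}
Passing from $\iota$ to $\iota^*$ exchanges the starred and unstarred quantities in \eqref{eq:AB}. So it changes the signs of $M_j$ and $N_j$, and it preserves the parameters \eqref{eq:params}. By \eqref{eq:MN},
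\[
N_j=p(N_{j+1}+n_{j+1}-n_{j+1}^*)\pm e_j .
\]
We claim that $v_p(N_j-i)\geq v\geq1$ implies $|i|\geq4v$. For $v=1$ this holds because $i\equiv\pm e_j\bmod p$. For $v\geq2$, write $i=p(i'+n_{j+1}-n_{j+1}^*)\pm e_j$ with $v_p(N_{j+1}-i')\geq v-1$. By induction,
\[
|i|\geq p(4v-5)-(p-4)\geq4v .
\]
The claim gives \eqref{NR} and $N_j\notin\Z$. As $k_j\geq\max(n_j,n_j^*)+2$, the weight $k$ is of type I for both indices.

On roots of unity, $\psi=\prod\omega_j^{1-c_j-2s_j}=\prod\omega_j^{e_j-2s_j}$. Hence $\kappa_{\iota^*}(k)=\kappa_\iota(k)^*$. The two sheets are defined with the same twist, so they consist of the same set $\mathscr P$ of tuples of local Galois representations.

Let $z$ be a point of $\cE$ of weight $\kappa_\iota(k)$ whose local representations lie in $\mathscr P$. Let $\delta_1'$ be its first character at $\fp$, and let $(\delta_1,\delta_2)$ be the parameter on the sheet. Then $\delta_1'=\delta_1$ on the units. By Proposition \ref{prop:galois}(d), a non-zero map as in \eqref{eq:hom} has zero image in $\cR(\delta_2)$. So it lands in $\cR(\delta_1)$, and $\delta_1'=\delta_1$. Thus $z$ lies on the sheet.

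Together with Lemma \ref{lem:classical}, this shows that $m_\iota$ is the dimension of the part of $S^{\rm cl}_{\kappa_\iota(k)}$ whose local representations lie in $\mathscr P$. The same holds for $\iota^*$, and the Atkin--Lehner operator identifies the two parts.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sheets}}
Proposition \ref{prop:twin} allows us to lower every non-zero $n_j$ by one. Repeating this, we may assume that $n=0$. By Proposition \ref{prop:const}, we may then take $k=(2,\dots,2)$. Put $\kappa=\kappa_\iota(k)$ and $\iota^*=(0,1-\ve)$.

After a global twist by a power of the pro-$p$ part of $\chi_{\rm cyc}$, the space $S^{\rm cl}_\kappa$ consists of classical forms of parallel weight two. Their type at $\fp$ is the principal series induced from the character
\[
\prod_jx_j^{s_j-\ve_je_j}y_j^{s_j-(1-\ve_j)e_j}
\]
of the torus $T$ of Section \ref{subsec:dim}. The restriction of $\St$ to a Borel subgroup is induced from the trivial character of $T$. So the multiplicity of $\sigma$ in this principal series is the multiplicity of the displayed character in the product in \eqref{eq:proj}, which is one. By \eqref{eq:mult}, $\dim S^{\rm cl}_\kappa=m$.

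Up to the twist defining the sheet, the local representation of any of these forms is a potentially crystalline deformation of $\rhobar$ with Hodge--Tate weights $0,-1$ and non-scalar tame type $\chi_{\iota,\fp}\oplus\chi_{\iota^*,\fp}$. The same is true of each $\rho_{k,\xi}$, which has the two periods attached to $\iota$ and $\iota^*$.

By \cite[Theorem 7.2.1]{EGS}, the corresponding framed deformation ring with fixed determinant is a power series ring over a ring $\cO[[X_i,Y_i]]/(X_iY_i-p)$, and has relative dimension $f+3$. In particular it is a domain. So the unframed deformation space, with varying determinant, is irreducible of dimension $f+1$. By the proof of Lemma \ref{lem:open}, the $\rho_{k,\xi}$ form a closed subspace of the same dimension. They therefore exhaust it.

Thus the local representations of every eigenform in $S^{\rm cl}_\kappa$ lie in $\mathscr P$. The proof of Proposition \ref{prop:twin} now gives $m_\iota=m$. \qed

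\subsection{Proof of Theorem \ref{thm:main}(b)}
Let $\iota$ be old in weight $k$ and satisfy \eqref{NR}. By Theorem \ref{thm:sheets} and Lemma \ref{lem:classical}, its sheet gives an $m$-dimensional space of classical forms of weight $k$, Iwahori level and trivial character at $p$. On this space $U_\fp$ has slope $v_p(\Delta_{\iota,\fp}(k))$.

By Lemma \ref{lem:bound}, this is less than $\frac12\sum_{j\in\Sigma_\fp}(k_j-2)$, which is the slope of a $\fp$-new form. So the forms are old at every $\fp$, and the eigenvalue of $U_\fp$ is the root of the Hecke polynomial of strictly smaller valuation. They are thus the stabilizations of an $m$-dimensional sum of eigenspaces in $S_k$, on which $T_\fp$ has the same slope.

An eigenform in $S_k$ has at most one stabilization of this kind. Distinct indices have disjoint sheets by Proposition \ref{prop:galois}(e), so they give disjoint sets of eigensystems in $S_k$. \qed

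\end{document}
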